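\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\sC}{\mathcal{C}}
\newcommand{\sG}{\mathcal{G}}
\newcommand{\sI}{\mathcal{I}}
\newcommand{\sJ}{\mathcal{J}}
\newcommand{\sL}{\mathcal{L}}
\newcommand{\sO}{\mathcal{O}}
\newcommand{\sU}{\mathcal{U}}
\newcommand{\sV}{\mathcal{V}}

\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemma}[theo]{Lemma}
\newtheorem{cor}[theo]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theo]{Definition}
\newtheorem{rem}[theo]{Remark}

\begin{document}

\title[Surfaces with $K^2<6\chi$]{Fundamental groups, coverings of bounded degree
and surfaces with $K^2<6\chi$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section*{Introduction}

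This paper concerns the relation between the fundamental group of a minimal complex
surface of general type and its invariants $K^2$ and $\chi$. The problem goes back
to Reid \cite{Re}, and for $p_g=0$ it has guided much of the search for new
surfaces (see \cite{BCP}, \cite{BC}). Basic examples are the primary Burniat
surfaces. They are free quotients of divisors in abelian threefolds, and lie on the
line $K^2=6\chi$, that is, $c_1^2=c_2$.

We show that this line is a threshold. Below it, a surface with a large linear
fundamental group is a covering of another surface, and the degree is bounded in
terms of $K^2/\chi$ alone.

Results of this kind are known for smaller values of $K^2/\chi$. If $K^2<3p_g-7$,
the canonical map is not birational (see \cite{Be}). For surfaces of maximal
Albanese dimension, Pardini \cite{Pa} proved that $K^2\geq4\chi$, and Lu and Zuo
\cite{LZ} proved that the Albanese map factors through a double covering if
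$K^2<\frac92\chi$. When the Albanese map is birational onto its image, Barja,
Pardini and Stoppino \cite{BPS} obtained $K^2\geq5\chi$. In this last case the
conjectured inequality $K^2\geq6\chi$ has just been proved in \cite{Sev}, in the
stronger form $K^2\geq6\chi+2q-6$.

We shall use the following standard notion.

\begin{definition}
A representation $\rho\colon\pi_1(S)\to GL_n(\CC)$ is \emph{big} if, for every
irreducible curve through a very general point of $S$, the fundamental group of
its normalization has infinite image under $\rho$.
\end{definition}

Our main result is the following.

\begin{theo}\label{main}
Let $0<\epsilon\leq2$ and $m:=\lceil180/\epsilon\rceil$. Let $S$ be a minimal
surface of general type with
$$K_S^2\leq(6-\epsilon)\chi(\sO_S),$$
and assume that $\pi_1(S)$ has a big semisimple representation $\rho$ which is not
unitary. Then there is a dominant rational map $f\colon S\dashrightarrow\Sigma$
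onto a surface, with
$$2\leq\deg f\leq m^{25m},$$
such that:
\begin{itemize}
\item[i)] every morphism from $S$ to a projective manifold with nef cotangent
bundle factors through $f$;
\item[ii)] if the image of $\rho$ is torsion free, then $\rho$ descends to a dense
Zariski open subset of $\Sigma$.
\end{itemize}
\end{theo}

The constant $6$ is optimal, and the degree cannot be bounded independently of
$\epsilon$ (section \ref{examples}). Representations of rank one give an extension
of the theorem of Lu and Zuo to the whole range $K^2<6\chi$.

\begin{cor}\label{alb}
Let $S$ be a minimal surface of general type and maximal Albanese dimension with
$K^2\leq(6-\epsilon)\chi$. Then the Albanese map factors through a rational map of
degree between $2$ and $m^{25m}$.
\end{cor}

The theorem does not require holomorphic one-forms, and it also yields

\begin{cor}\label{sub}
Let $S$ be a minimal surface of general type. Assume that a finite \'etale cover of
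$S$ is birational to a surface, with arbitrary singularities, in an abelian variety
or in a smooth compact quotient of a bounded symmetric domain. Then $K^2\geq6\chi$.
In particular $K^2\geq6$ if $p_g=0$.
\end{cor}

For abelian varieties this is contained in \cite{Sev}, which we do not use.

The proof has two parts. In sections \ref{diag} and \ref{base} we study divisors on
$S\times S$ with high multiplicity along the diagonal. If $c_1^2<c_2$, their base
locus contains a self-correspondence of $S$ of bounded degree with a large curve of
fixed points. In section \ref{closure} we show that such a correspondence generates
a \emph{finite} equivalence relation, provided that it preserves a nef class. The
representation $\rho$ supplies this class in section \ref{proof}.

The passage to \'etale covers follows \cite{Pa}, and the reduction of a vanishing
statement to a base locus is modelled on \cite{Ku} and \cite{Br}. Rational curves
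are handled with the Stein deformations of \cite{La} and \cite{BO}. We do not know
whether a map of bounded degree exists without any assumption on $\pi_1(S)$.

\section{Burniat surfaces and cyclic coverings}\label{examples}

In Inoue's description (\cite{In}, see also \cite{BC}), a primary Burniat surface
is the quotient by a free action of $(\ZZ/2)^3$ of a smooth divisor $\hat X$ of
multidegree $(2,2,2)$ in a product of three elliptic curves. One has
$K_{\hat X}^2=48$ and $\chi(\sO_{\hat X})=8$. The inclusion of $\hat X$ does not
factor through a map of degree $\geq2$. Hence theorem \ref{main} fails for
$\epsilon=0$, whatever the bound on the degree, and corollary \ref{sub} is sharp.

Next let $S\to A$ be a simple cyclic covering of an abelian surface, of prime
degree $d$, branched on a smooth ample curve in $|dL|$. Then
$$K_S^2=d(d-1)^2L^2,\qquad \chi=\frac{L^2}2\sum_{i<d}i^2,\qquad
\frac{K_S^2}{\chi}=6-\frac6{2d-1}.$$
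A map $f$ as in theorem \ref{main} must have degree $d$. So the best bound on the
degree grows at least like $3/\epsilon$. We have not tried to optimize ours.

From now on $S$ is a minimal surface of general type and $K:=K_S$. A rational curve
is an irreducible, possibly singular, curve of geometric genus $0$. We often use
that, by the index theorem, a nonzero nef class on a surface has positive
intersection with every nef and big class.

\section{The blow-up of the diagonal}\label{diag}

Let $Y$ be the blow-up of $S\times S$ along the diagonal $\Delta$, with exceptional
divisor $E$. For a divisor $L$ on $S$, denote by $L_1,L_2$ its two pull-backs to
$Y$. Then $E=\PP(\Omega^1_S)$, $\sO_E(-E)=\sO(1)$ and $K_Y=K_1+K_2+E$.

Fix a reduced curve $\sC\subset S$, possibly empty, with negative definite
intersection matrix. Let $\Theta\subset Y$ be the inverse image of $\sC\times\sC$.
It has dimension $\leq2$, and we denote its ideal by $\sI$. For a coherent sheaf
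$\sG$ on $Y$ set
$$\hat H^i(\sG):=\varprojlim H^i(Y,\sG/\sI^\nu\sG),\qquad
\hat h^i(\sG):=\dim\hat H^i(\sG).$$
This is the cohomology of the formal completion along $\Theta$.

\begin{lemma}\label{local}
If $\sL=\sO_Y(L_1+L_2-kE)$, then $\hat h^2(\sL)\leq\hat h^1(\sL)$.
\end{lemma}

\begin{proof}
A strictly pseudoconvex neighbourhood of $\sC$ contains no $(-1)$-curves. By
\cite{La}, \cite{BO} it has, after shrinking, a deformation
$t\colon\sU\to\mathbb D$ over a disc whose fibres for $t\neq0$ are Stein. After
shrinking again, there is a proper map $\sU\to\mathcal X$ which contracts the
connected components of $\sC$ to points and is an isomorphism elsewhere
(\cite{Ri}).

Let $\mathcal Y$ be the blow-up of $\sU\times_{\mathbb D}\sU$ along the diagonal.
Near $\sC$, the divisor $L$ is equivalent to a combination of discs transversal to
$\sC$, and these extend to $\sU$. Hence $\sL$ extends to a line bundle $\sL'$ on
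$\mathcal Y$.

The proper map $\tau\colon\mathcal Y\to\mathcal X\times\mathcal X$ has fibres of
dimension $\leq1$, apart from finitely many fibres whose union is $\Theta$.
Therefore $R^3\tau_*\sL'=0$, and $\mathcal M:=R^2\tau_*\sL'$ has finite length. The
sequence
$$0\to\sL'\xrightarrow{\ t\ }\sL'\to\sL\to0$$
shows that $R^2\tau_*\sL$ is the cokernel of $t$ on $\mathcal M$, and that
$R^1\tau_*\sL$ maps onto the kernel. Kernel and cokernel have the same length, and
we conclude by the theorem on formal functions.
\end{proof}

Let $Z\subset Y$ be an irreducible surface not contained in $\Theta$. We compute
intersection numbers on a resolution, again denoted by $Z$. We write
$p,q\colon Z\to S$ for the two projections, and $\Theta_Z$ for the sum of the
curves of $Z$ which map into $\Theta$.

\begin{definition}
$Z$ is \emph{harmless} for a $\QQ$-divisor $D$ on $Y$ if there is a nef class
$R\in N^1(Z)_\RR$ with $R\cdot\Theta_Z=0$ and $R\cdot D>0$.
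\end{definition}

\begin{prop}\label{ineq}
Let $H$ be an ample $\QQ$-divisor on $S$ and $D:=H_1+H_2-E$. Assume that
$D=\lambda(D_0+D_1)$, where $\lambda\in\QQ_{>0}$, $D_1$ is an ample $\QQ$-divisor,
and $D_0$ moves in a linear system whose base scheme $T$ has dimension $\leq2$. If
all the surfaces of $T$ not contained in $\Theta$ are harmless for $D$, then
$$c_2(S)\leq K^2+8K\cdot H+24H^2.$$
\end{prop}

\begin{proof}
Call a coherent sheaf $\sG$ \emph{negligible} if its support has dimension $\leq2$
and $H^2(Y,\sI^\nu\sG)=0$ for $\nu\gg0$. Sheaves supported on a curve or on
$\Theta$ are negligible, and so are quotients of negligible sheaves. The same holds
for extensions. Indeed, if $\sG'\subset\sG$, then
$(\sG'\cap\sI^\nu\sG)/\sI^\nu\sG'$ is supported on
$\Theta\cap\operatorname{Supp}(\sI^\nu\sG)$, which has dimension $\leq1$ for
$\nu\gg0$.

Let $n$ be large and divisible, $r:=\lambda n$, and $\sL:=\sO_Y(K_Y+nD)$.

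\smallskip\noindent
1) \emph{For $1\leq j\leq r$, the sheaf $\sO_T(K_Y+jD_0+rD_1)$ is negligible.}

Fix a filtration of $\sO_T(K_Y)$ whose quotients have the form $\sO_Z(B)$, with
$Z\subset T$ integral and $B$ a divisor on $Y$. We only need to consider surfaces
$Z\not\subset\Theta$. Fix an embedding of the dualizing sheaf of $Z$ in some
$\sO_Z(B')$.

If $\sO_Z(B+jD_0+rD_1)$ is not negligible, Serre duality gives a nonzero section of
$B'-B-jD_0-rD_1$ on $Z\setminus\Theta$. On the resolution, its poles lie on
$\Theta_Z$. Intersecting with the class $R$ of the definition, we get
$$R\cdot(B'-B)\geq R\cdot(jD_0+rD_1)\geq r\min\{R\cdot D_1,\ R\cdot(D_0+D_1)\}.$$
The minimum is positive, so this is impossible for $r$ large.

\smallskip\noindent
2) \emph{We have $\chi(\sL)\leq h^0(\sL)$.}

Let $\mathfrak b$ be the ideal of $T$, and $\sJ\supset\mathfrak b^r$ the multiplier
ideal of $\mathfrak b^r$. For $0\leq i<r$, the sheaf
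$\sL\otimes\mathfrak b^i/\mathfrak b^{i+1}$ is a quotient of a sum of copies of the
sheaf in 1) with $j=r-i$. Hence $\sG:=\sL/\sJ\sL$ is negligible. For $\nu\gg0$ the
map $H^i(\sG)\to H^i(\sG/\sI^\nu\sG)$ is therefore surjective for $i=1$ and
bijective for $i=2$. Thus $\hat h^1(\sG)\leq h^1(\sG)$ and $\hat h^2(\sG)=h^2(\sG)$.

By Nadel vanishing, $H^i(\sJ\sL)=0$ for $i>0$. Let $\bar S$ be the analytic surface
obtained by contracting $\sC$. Relative vanishing (\cite{Na}) for
$Y\to\bar S\times\bar S$ gives also $\hat H^i(\sJ\sL)=0$ for $i>0$. So in positive
degrees we may replace $\sG$ by $\sL$. We obtain $h^3(\sL)=h^4(\sL)=0$ and, by
lemma \ref{local},
$$h^2(\sL)=\hat h^2(\sL)\leq\hat h^1(\sL)\leq h^1(\sL).$$

\smallskip\noindent
3) Set $L:=K+nH$, so that $\sL=\sO_Y(L_1+L_2-(n-1)E)$. By Kodaira vanishing,
$h^0(\sL)\leq h^0(L)^2=\chi(L)^2$. Filtering by the powers of the ideal of
$\Delta$, we deduce from 2) that
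$$0\leq\chi(L)^2-\chi(\sL)=\sum_{k=0}^{n-2}\chi\bigl(S^k\Omega^1_S(2L)\bigr).$$
By Riemann--Roch, the $k$-th term is
$$\frac{k^3}6(K^2-c_2)+k^2n\,K\cdot H+2kn^2H^2+O(n^2).$$
The sum is then $\frac{n^4}{24}(K^2-c_2+8K\cdot H+24H^2)+O(n^3)$.
\end{proof}

\section{The base locus on $S\times S$}\label{base}

\begin{definition}
$S$ has \emph{property $(P_k)$} if $K^2\geq k$ and only finitely many irreducible
curves $C\subset S$ satisfy $K\cdot C\leq k$.
\end{definition}

\begin{rem}\label{points}
Set $V:=H^0(S,5K)$. If $(P_k)$ holds, any $k$ points outside these curves impose
independent conditions on $V$. Indeed, by \cite{BS}, if $L$ is nef, $L^2\geq4k+1$
and $|K+L|$ does not separate $k$ given points, then one of them lies on a curve
$C$ with $L\cdot C<2k$. We apply this to $L=4K$.
\end{rem}

In this section we fix $m\geq72$, set $c:=2m^4$, and assume that:
\begin{itemize}
\item[-] $S$ has property $(P_{c+1})$ and $K^2\leq(6-180/m)\chi$;
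\item[-] the union $\sC$ of the rational curves with $K\cdot C\leq m$ is negative
definite.
\end{itemize}
Let $W\subset V\otimes V$ be the space of sections on $S\times S$ which vanish to
order $\geq m$ along $\Delta$, and let $\mathbf B$ be their common zero set. It is
invariant under the exchange of the factors and under $\operatorname{Aut}(S)$.

\begin{lemma}\label{degree}
The components of $\mathbf B$ which dominate both factors are surfaces, and their
total degree over each factor is at most $c$.
\end{lemma}

\begin{proof}
Since $|5K|$ is birational, the sections $s\,ds'-s'\,ds$, for $s,s'\in V$,
generically generate $\Omega^1_S(10K)=T_S(11K)$. Hence $\Omega^1_S$ embeds in
$\sO_S(11K)^{\oplus2}$. For $n\geq5$ we have
$h^0(nK)=\chi+\binom n2K^2\leq\frac{n^2}{20}\dim V$. Therefore
\begin{align*}
\operatorname{codim}W&\leq\sum_{k<m}h^0\bigl(S^k\Omega^1_S(10K)\bigr)\\
&\leq\dim V\sum_{k<m}\frac{(k+1)(11k+10)^2}{20}\leq c\dim V.
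\end{align*}
If $s_0,\dots,s_c\in V$ were independent on the general fibre of $\mathbf B$ over
the first factor, then $V\otimes\langle s_0,\dots,s_c\rangle$ would meet $W$
trivially, which is impossible. So this fibre imposes at most $c$ conditions on
$V$, and remark \ref{points} applies.
\end{proof}

In particular $W\neq0$, and its fixed divisor has the form $F\times S+S\times F$.
Removing the fixed part on $Y$, we get a linear system of class
$$D_0:=L_1+L_2-m'E,\qquad L:=5K-F,\quad m'\geq m,$$
whose base scheme $T$ has dimension $\leq2$. Restricting to a general
$\{x\}\times S$ shows that $L$ is nef. Let $H'$ be ample and set
$$H:=\frac1{m'}L+\frac1mK+\eta H',\qquad D:=H_1+H_2-E,$$
with $\eta>0$ small and rational. For $0<\eta'\ll\eta$, the divisor
$D-\frac{1-\eta'}{m'}D_0$ is ample. Hence $D$ has the form required in proposition
\ref{ineq}.

On the other hand $K\cdot H\leq\frac6mK^2+O(\eta)$ and
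$H^2\leq\frac{36}{m^2}K^2+O(\eta)$, whereas
$$c_2-K^2=12\chi-2K^2>\frac{60}mK^2\geq\Bigl(\frac{48}m+\frac{864}{m^2}\Bigr)K^2.$$
So the conclusion of proposition \ref{ineq} fails, and some surface $Z\subset T$,
not contained in $\Theta$, is not harmless. We now go through the possible
positions of $Z$. Fix a nef and big $\QQ$-divisor $Q$ on $S$ which is orthogonal to
the components of $\sC$.

\subsection{Surfaces contained in $E$}
If $Z$ lies over a curve $C\not\subset\sC$, let $R$ be a fibre of its ruling. Then
$R\cdot\Theta_Z=0$ and $R\cdot D=1$.

If $Z$ dominates $S$, take $R=p^*Q$. By Miyaoka's theorem \cite{Mi}, $\Omega^1_S$
is nef on a general curve in a large multiple of any ample class. Since $Q$ is a
limit of ample classes, $R\cdot(-E)\geq0$, whence $R\cdot D>0$.

In the remaining cases $Z\not\subset E$, and we identify $Z$ with its image in
$S\times S$.

\subsection{Surfaces dominating neither factor}
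Here $Z=C\times C'$, and by symmetry we may assume $C'\not\subset\sC$. A general
fibre $R$ of $q$ misses $\Theta_Z$. If $C\neq C'$, it also misses $E$, so
$R\cdot D>0$. If $C=C'$ is rational, then $R\cdot D=H\cdot C-1>0$ by the choice of
$\sC$.

If $C=C'$ is not rational, let $R$ be the pull-back of an ample class under the
difference map to the Jacobian of the normalization of $C$. This map contracts
$E|_Z$ and $\Theta_Z$, so $R\cdot\Theta_Z=0$ and $R\cdot D>0$.

\subsection{Surfaces dominating exactly one factor}
Say $p$ is dominant. If $q(Z)$ is a point or a component of $\sC$, then $R=p^*Q$ is
orthogonal to $E$ and to $\Theta_Z$, and $Z$ is harmless.

Otherwise let $y$ be a general point of the curve $q(Z)$, and let $R$ be a
component of $q^{-1}(y)$. It misses $\Theta_Z$ and maps birationally to a curve
$C:=p(R)$. We have $R\cdot D=H\cdot C-\mu$, where $\mu:=\operatorname{mult}_yC$.
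Assume that $H\cdot C\leq\mu$. As $y$ varies, the curves $C$ cover $S$, so
$C^2\geq\mu(\mu-1)$ by \cite{EL}. Since $H^2\geq K^2/m^2>2$, the index theorem
gives $C^2<\mu^2/2$. Hence $\mu=1$ and $K\cdot C\leq m$, contradicting $(P_{c+1})$.

\smallskip
All these surfaces are therefore harmless, and we have proved

\begin{prop}\label{corr}
$\mathbf B$ contains a surface $Z\neq\Delta$, dominating both factors, such that
\begin{equation}\label{close}
m\,R\cdot E\ \geq\ R\cdot(p^*K+q^*K)
\end{equation}
for every nef class $R$ on $Z$ with $R\cdot\Theta_Z=0$.
\end{prop}

\section{The equivalence relation generated by a correspondence}\label{closure}

If $a\neq b$ are two morphisms from a smooth surface to $S$, we denote by $E(a,b)$
the divisorial part of the subscheme $\{a=b\}$.

\begin{prop}\label{finite}
Let $c,m$ be any positive integers and $N:=(5m+1)(c+1)^{5m}+1$. Assume that $S$ has
property $(P_{(c+1)N})$, and let $P\in N^1(S)_\RR$ be nef and nonzero.

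Consider finitely many pairs $p\neq q$ of generically finite morphisms from smooth
projective surfaces to $S$. Write $x\to x'$ if $(x,x')$ lies in the image of one of
the maps $(p,q)$. Assume that at most $c$ arrows start from a general point, and
that each pair satisfies
$$p^*P\equiv q^*P,\qquad\deg q\leq\deg p,\qquad
m\,E(p,q)\cdot p^*P\geq p^*K\cdot p^*P.$$
For $x\in S$ general, let $A(x)\ni x$ be the set of points which can be reached
from $x$ by following arrows. Then $|A(x)|\leq N$, and $A(x')=A(x)$ for all
$x'\in A(x)$.
\end{prop}

We first set up the notation. We work with the points of $S$ over an algebraic
closure of $\CC(S)$ which lie above the generic point. For such a point $x$, let
$A_s(x)$ be the set of points reached in at most $s$ steps. Its cardinality does
not depend on $x$ and is at most $(c+1)^s$.

Fix $x_0$ and a set $A:=A_s(x_0)$. Choose a smooth projective surface $X$ on which
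all the elements of $A$ become morphisms $a\colon X\to S$. The class $P_X:=a^*P$
does not depend on $a$. Set
$$h(a):=a^*K\cdot P_X=\deg(a)\,K\cdot P>0.$$
For an arrow $a\to b$, the hypotheses give, by pull-back,
\begin{equation}\label{arrow}
h(b)\leq h(a),\qquad m\,E(a,b)\cdot P_X\geq h(a).
\end{equation}

Let $C\subset X$ be an irreducible curve with $P_X\cdot C>0$. Observe that no
$a\in A$ contracts $C$. Let $\sO$ be the local ring of $X$ along $C$, with
uniformizer $t$. For $B\subset A$, let $V_B$ be the kernel of the evaluation map
$$V\otimes\sO\to\bigoplus_{b\in B}b^*\sO_S(5K)\otimes\sO.$$
It is a direct summand of $V\otimes\sO$. The key point is that the fixed curves of
all the arrows of a path add up.

\begin{lemma}\label{fold}
Let $x_0\to x_1\to\dots\to x_r$ be a path with $1\leq r\leq s$, and let $e_i$ be
the multiplicity of $C$ in $E(x_i,x_{i+1})$. If $v\in V_{A_{r-1}(x_0)}$, then
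$v(x_r)$ is divisible by $t^{e_0+\dots+e_{r-1}}$.
\end{lemma}

\begin{proof}
For $i<r$ set $B_i:=A_{r-i-1}(x_i)$ and $B_i':=A_{r-i-1}(x_{i+1})$, and set
$B_r:=\emptyset$. Then
$$B_{i+1}\subset B_i\cap B_i',\qquad x_r\in B_i'.$$

Associating to $x$ the space of sections which vanish on $A_{r-i-1}(x)$ defines a
rational map from $S$ to a Grassmannian of $V$. This map is regular at the generic
point of the curve $x_i(C)$. Since $x_i$ and $x_{i+1}$ agree modulo $t^{e_i}$, so
do the submodules $V_{B_i}$ and $V_{B_i'}$.

Thus each $v\in V_{B_i}$ can be written as $v=v'+t^{e_i}w$, with $v'\in V_{B_i'}$
and $w\in V\otimes\sO$. Both $v$ and $v'$ vanish on $B_{i+1}$, hence
$w\in V_{B_{i+1}}$. Moreover $v(x_r)=t^{e_i}w(x_r)$. It suffices to apply this for
$i=0,\dots,r-1$ in turn.
\end{proof}

\begin{proof}[Proof of proposition \ref{finite}]
Assume that $|A_s(x_0)|>N$ for some $s$, and take $s$ minimal. Then $A=A_s(x_0)$
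has at most $(c+1)N$ elements. For $a\in A$, let $r(a)$ be the length of a shortest
path from $x_0$ to $a$. Number the elements $a_1=x_0,a_2,\dots$ of $A$ so that $r$
is nondecreasing.

Let $\sV_j\subset V\otimes\sO_X$ be the kernel of the evaluation at
$a_1,\dots,a_j$. By remark \ref{points}, $\sV_{j-1}/\sV_j$ is a nonzero subsheaf of
$a_j^*\sO_S(5K)$. Write its first Chern class as $5a_j^*K-G_j$, with $G_j\geq0$.
Since $(V\otimes\sO_X)/\sV_{|A|}$ is globally generated, its first Chern class is
effective, and so
$$\sum_jG_j\cdot P_X\leq5\sum_{a\in A}h(a).$$

Let $j\geq2$, and let $x_0\to\dots\to x_r=a_j$ be a shortest path. All the elements
of $A_{r-1}(x_0)$ precede $a_j$. Lemma \ref{fold} and (\ref{arrow}) therefore give
$$m\,G_j\cdot P_X\geq\sum_{i<r}h(x_i)\geq h(x_0)+(r-1)h(a_j).$$
Combining the two inequalities, and using $h(a)\leq h(x_0)$, we find
$$(|A|-1)\,h(x_0)\leq\sum_{a\in A}\bigl(5m+1-r(a)\bigr)h(a)
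\leq(5m+1)\,|A_{5m}(x_0)|\,h(x_0).$$
Hence $|A|\leq N$, a contradiction.

So $|A(x)|\leq N$. If $x'\in A(x)$, then $A(x')\subset A(x)$, and the two sets have
the same cardinality. These statements on generic points spread out to a Zariski
open subset of $S$.
\end{proof}

\section{Surfaces with a big representation}\label{proof}

Let $S$, $\rho$ and $m$ be as in theorem \ref{main}. Set $\Lambda:=\rho(\pi_1(S))$,
and let $\tilde S\to S$ be the Galois covering with group $\Lambda$. This group is
infinite. By the theorems of Malcev and Selberg, it is residually finite and
virtually torsion free.

\begin{lemma}\label{cover}
For each $k$ there is a torsion free normal subgroup $\Lambda'\subset\Lambda$ of
finite index such that $S':=\tilde S/\Lambda'$ has property $(P_k)$.
\end{lemma}

\begin{proof}
First choose $\Lambda'$ torsion free with $K_{S'}^2>2k^2$. The curves of canonical
degree $\leq k$ form a bounded family. By the index theorem, those which move have
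self-intersection $0$ and are the fibres of a single fibration. If this fibration
exists, the fundamental group of its smooth fibres has infinite image in $\Lambda$,
since $\rho$ is big. We shrink $\Lambda'$ until the image in $\Lambda/\Lambda'$ has
grown by a factor larger than $k$. Then no curve of canonical degree $\leq k$
moves.
\end{proof}

\begin{lemma}\label{rational}
Let $\sC_0\subset S'$ be a connected union of finitely many rational curves. Then
$\sC_0$ is negative definite, and $\rho$ is trivial on $\pi_1(\sC_0)$.
\end{lemma}

\begin{proof}
Consider the covering of $S'$ associated to the intersection of the kernels of all
semisimple representations $\pi_1(S')\to GL_n(\CC)$. By Eyssidieux's theorem
\cite{Ey}, it has a proper map with connected fibres onto a Stein space. As $\rho$
is big, this map is bimeromorphic.

A connected component of the inverse image of $\sC_0$ is a union of compact curves,
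hence is contracted to a point. It is therefore compact and negative definite. So
$\sC_0$ is negative definite, and $\rho(\pi_1(\sC_0))$ is a finite subgroup of the
torsion free group $\Lambda'$.
\end{proof}

\begin{rem}\label{higgs}
By \cite{Co} and \cite{Si}, the flat bundle of $\rho$ has a harmonic metric, with
Higgs field $\theta$. The $(1,1)$-form
$\omega_\rho:=i\operatorname{tr}(\theta\wedge\theta^*)$ is closed and semipositive.
It depends only on the isomorphism class of $\rho$, commutes with pull-back by
morphisms of projective manifolds, and vanishes only if $\rho$ is unitary. Thus
$\omega_\rho$ defines a nonzero nef class $P$ on $S$ and on its finite \'etale
covers, and $P\cdot C=0$ for every rational curve $C$.
\end{rem}

We are now ready to prove the results stated in the introduction.

\begin{proof}[Proof of theorem \ref{main}]
Set $c:=2m^4$. The number $N$ of proposition \ref{finite} is at most $m^{25m}$.
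Choose $\pi\colon S'\to S$ as in lemma \ref{cover}, with $k=(c+1)N$. By lemma
\ref{rational}, section \ref{base} applies to $S'$. Let $p,q\colon Z\to S'$ be
given by proposition \ref{corr}. Note that $E|_Z=E(p,q)$.

\smallskip\noindent
1) \emph{The fixed locus is big.} If $E|_Z+\Theta_Z$ were not big, it would be
orthogonal to a nonzero nef class, contradicting (\ref{close}). Let $G$ be the
positive part of its Zariski decomposition. Being nef and big, $G$ has connected
support $|G|$. This support is not contained in $\Theta_Z$, since $G\cdot p^*Q>0$.
Hence $(p,q)$ maps $|G|$ into the connected component of
$\Delta\cup(\sC\times\sC)$ which contains $\Delta$, namely
$$\Xi:=\Delta\cup\bigcup_i(\sC_i\times\sC_i),$$
where the $\sC_i$ are the connected components of $\sC$.

\smallskip\noindent
2) \emph{$Z$ preserves $\rho$.} By lemma \ref{rational}, the covering
$\tilde S\to S'$ is trivial over each $\sC_i$. Its two pull-backs to $\Xi$ are
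therefore isomorphic, by an isomorphism which is the identity on $\Delta$. So, for
a base point in $|G|\cap E$, the homomorphisms
$\rho p_*,\rho q_*\colon\pi_1(Z)\to\Lambda'$ agree on $\pi_1(|G|)$.

The pull-back of $G$ to a connected finite \'etale cover of $Z$ is nef and big,
hence connected. Thus $\pi_1(|G|)$ maps onto every finite quotient of $\pi_1(Z)$.
Since $\Lambda'$ is residually finite, $\rho p_*=\rho q_*$. By remark \ref{higgs},
$p^*P\equiv q^*P$.

\smallskip\noindent
3) \emph{Construction of $f$.} By symmetry we may assume $\deg q\leq\deg p$.
Consider the pairs $(\gamma p,\gamma q)$ for $\gamma\in\Lambda/\Lambda'$. Their
images lie in $\mathbf B$, so by lemma \ref{degree} at most $c$ arrows start from a
general point. Since $p^*P\cdot\Theta_Z=0$, inequality (\ref{close}) applies to
$R=p^*P$. All the hypotheses of proposition \ref{finite} are then satisfied on
$S'$.

We have $A(\gamma x)=\gamma A(x)$. Hence the sets $\pi(A(x))$ form a partition of a
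Zariski open subset of $S$ into sets of the same cardinality $d\leq N$. The maps
$p\neq q$ agree at some point and $\pi$ is \'etale, so $\pi p\neq\pi q$ and
$d\geq2$. Let $\Sigma$ be the image of the rational map
$$f\colon S\dashrightarrow\operatorname{Sym}^dS,\qquad\pi(x)\mapsto\pi(A(x)).$$
The general fibres of $f$ are the sets $\pi(A(x))$, so $\deg f=d$.

\smallskip\noindent
4) \emph{Proof of i).} Let $g\colon S\to M$ be a morphism, with $\Omega^1_M$ nef.
It suffices to show that $g\pi p=g\pi q$. Since $M$ contains no rational curves,
$g\pi$ contracts each $\sC_i$. By 1), the two maps agree on $|G|$.

Assume that they are distinct. After blowing up $Z$, the subscheme where they agree
is an effective divisor $G'$ whose support contains $|G|$. Then $G\cdot G'>0$. But
$\sO_{G'}(-G')$ is a quotient of the pull-back of $\Omega^1_M$, the conormal bundle
of the diagonal of $M$. So $G'\cdot C\leq0$ for every component $C$ of $G'$, whence
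$G\cdot G'\leq0$, a contradiction.

\smallskip\noindent
5) \emph{Proof of ii).} By 2), $p$ and $q$ lift to $\Lambda'$-equivariant maps
$\tilde p,\tilde q\colon Z\times_{p,S'}\tilde S\to\tilde S$. These agree above the
part $E_G$ of $E|_Z$ which is supported on $|G|$. Note that $E_G\cdot p^*P>0$,
because $G\cdot p^*P>0$ and $\Theta_Z\cdot p^*P=0$. The pairs
$(\gamma\tilde p,\gamma\tilde q)$, for $\gamma\in\Lambda$, define arrows and sets
$\tilde A(\tilde x)$ in $\tilde S$.

Let $\Lambda''\subset\Lambda'$ be normal of finite index in $\Lambda$. The induced
pairs on $\tilde S/\Lambda''$ satisfy the conditions of proposition \ref{finite},
with new constants $c,m$ which do not depend on $\Lambda''$. By lemma \ref{cover},
the proposition applies as soon as $\Lambda''$ is small enough. Since $\Lambda$ is
residually finite, it follows that, for $\tilde x$ very general, the sets
$\tilde A(\tilde x)$ are finite and are pairwise equal or disjoint.

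If $\gamma\tilde x\in\tilde A(\tilde x)$, then $\gamma$ preserves this finite set
and so has finite order. If $\Lambda$ is torsion free, $\tilde A(\tilde x)$
therefore maps bijectively onto a fibre of $f$. Over a Zariski open subset of
$\Sigma$ where all the maps involved are \'etale, this is a descent datum for the
covering $\tilde S\to S$.
\end{proof}

\begin{proof}[Proof of corollary \ref{alb}]
Choose an injective homomorphism from $H_1(S,\ZZ)$ modulo torsion to $\RR_{>0}$.
The resulting character of $\pi_1(S)$ is not unitary. It is big, since a curve
through a general point is not contracted by the Albanese map. Now apply part i) of
theorem \ref{main}.
\end{proof}

\begin{proof}[Proof of corollary \ref{sub}]
We may replace $S$ by the given cover. The ambient manifold $M$ has nef cotangent
bundle and no rational curves, so we have a morphism $g\colon S\to M$ which is
birational onto its image. If $M$ is an abelian variety, take $\rho$ as above.

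If $M$ is a quotient of a bounded symmetric domain, let $\rho$ be the pull-back of
the adjoint representation of $\pi_1(M)$, which is semisimple, faithful and
discrete. Then $\rho$ is semisimple by \cite{Si}. If a curve has finite monodromy,
a finite cover of its normalization maps to the bounded domain, so $g$ contracts
the curve. Hence $\rho$ is big. Its image is infinite and discrete, so it is not
unitary.

If $K^2<6\chi$, theorem \ref{main} would factor $g$ through a map of degree at
least $2$, which is absurd.
\end{proof}

\end{document}
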